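\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}
\def\CK{\mathcal K}\def\tA{\tilde A}\def\hmu{\hat\mu}\def\eps{\epsilon}
\def\QH{\operatorname{QH}}\def\CF{\operatorname{CF}}\def\HF{\operatorname{HF}}
\def\ord{\operatorname{ord}}\def\pt{\mathrm{pt}}

\begin{document}

\title{The Conley conjecture for blow-ups of aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blow up a closed symplectically aspherical manifold of dimension at least six
at any number of points, with equal sizes. We show that every Hamiltonian
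diffeomorphism of the resulting manifold has infinitely many periodic points,
and that the minimal periods are unbounded when the fixed points are isolated.
These manifolds are positively monotone and have non-zero Gromov--Witten
invariants, so they lie outside the range predicted by the Chance--McDuff
conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ginzburg proved that a Hamiltonian diffeomorphism of a closed symplectically
aspherical manifold has infinitely many periodic points, \cite{Gi}, following
the work of Salamon and Zehnder, Franks and Handel, and Hingston,
\cite{SZ,FH,Hi}. We show that this property survives a monotone blow-up at
points. The proof studies the quantum Steenrod operations and the quantum
connection on a subquotient of the Floer complex of a high iterate.

\subsection{Principal results}

\begin{Theorem}\label{thm:main}
Let $X$ be a closed connected symplectically aspherical manifold of dimension
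$2n\geq6$, and let $W$ be a symplectic blow-up of $X$ at finitely many points,
all of the same size. Then every Hamiltonian diffeomorphism of $W$ with
isolated fixed points has periodic points of arbitrarily large minimal period.
\end{Theorem}

\begin{Corollary}
Every Hamiltonian diffeomorphism of $W$ has infinitely many periodic points.
\end{Corollary}

There is no non-degeneracy assumption, and no condition on $\pi_1(X)$ or on the
number of points.

The theorem of \cite{Gi} has been extended to Calabi--Yau and negative monotone
manifolds, \cite{GG1,He,GG3}, and then to manifolds with no spherical class on
which $\omega$ and $c_1$ are both positive, \cite{GG5}. The Chance--McDuff
conjecture predicts it whenever the Gromov--Witten invariants vanish. A line in
an exceptional divisor of $W$ violates both conditions, and $c_1(W)$ is not
nilpotent in quantum cohomology. What remains true is that $W$ is not uniruled.
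On non-uniruled manifolds, infinitely many periodic points are known to exist
for special maps: those with the homologically minimal number of fixed points
and those with only hyperbolic periodic points; see \cite{BSWX} and the earlier
papers \cite{Sh2,CGG}.

\begin{Remark}
The natural goal is the Conley conjecture for all non-uniruled manifolds, and we
do not reach it. Equality of the sizes is used to make $W$ monotone. Proposition
\ref{prop2} uses the quantum cohomology of $W$ over $\Z$. The last step needs
the minimal Chern number, here $n-1$, to exceed $n/2$.
\end{Remark}

\subsection{Methods}

Suppose that the minimal periods are bounded. As in \cite{Hi,Gi}, we get a
contradiction by finding a symplectically degenerate maximum. When the Floer
differential vanishes, the argument of \cite{Sh2,CGG,BSWX} provides one: the
quantum Steenrod power of the point class is divisible by $u^{n(p-1)}$, where $u$
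is the equivariant parameter, and only a symplectically degenerate extremum
allows such divisibility. In general the divisibility holds only modulo
boundaries, and it says nothing about individual orbits.

We work instead on one level of the augmented action filtration, cf.\
\cite{GG4}. Shelukhin's method, \cite{Sh1}, shows that there is no differential
inside a level. A level is a finite-rank commutative algebra, usually much larger
than the image of quantum cohomology in it. Its characters replace the point
class, and we recover the divisibility in two steps.

First, the Steenrod operator of a character has rank one. It is the product of
two copies of the Steenrod power divided by $u^{n(p-1)}$, and it has no poles.
This gives half of the divisibility.

Second, the Steenrod power is horizontal, so its order of vanishing is governed
modulo $p$ by the residue of the connection. We show that the residue is defined
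over $\Z$, independently of $p$. For this, the loop rotation is realized on the
$k$-th iterate with action error $o(k)$. An argument going back to Katz,
\cite{Ka}, and used for the quantum connection in \cite{Ch}, shows that the
eigenvalues of the residue are rational, and hence integers. The missing
divisibility is then a multiple of $p(n-1)$ up to a bounded error. By the first
step it is at most about $pn/2$, and so it is bounded from above.

\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes conventions and recalls the tools. The Floer
cohomology of a level is constructed in Section \ref{sec:level}. Section
\ref{sec:proof} reduces Theorem \ref{thm:main} to Propositions \ref{prop1} and
\ref{prop2}, which are the two steps above. They are proved in Sections
\ref{sec:prop1} and \ref{sec:prop2}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

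Let $\pi\colon W\to X$ be the blow-down and $E_1,\dots,E_m$ the exceptional
divisors. Put $E=\bigcup E_i$, $h_i=-\mathrm{PD}[E_i]$, $h=\sum h_i$ and $N=n-1$.
On $\pi_2(W)$ we have $c_1=Nh$ and $[\omega]=\lambda h$, where $\lambda>0$ is the
size of the blow-up. Set $\kappa=\lambda/2N$. For a ground ring $R$, let
$\Lambda=R[q^{\pm1}]$ with $|q|=2N$.

Let $H$ be a one-periodic Hamiltonian generating $\varphi$. For $k\in\Z$, the
Hamiltonian $H^{(k)}_t=kH_{kt}$ generates $\varphi^k$. Its Floer complex $\CF(k)$
is generated by the capped contractible orbits of a small non-degenerate
perturbation. The action $A$, the Conley--Zehnder index $\mu$ and the mean index
$\hmu$ are normalized as in \cite{Gi}, so that a small non-degenerate maximum has
$\mu=n$. We use the degree $|y|=n-\mu(y)$. Thus the differential $d$ has degree
one and decreases the action, $q$ decreases the action by $\lambda$, and
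$\HF^*(k)=\QH^*:=H^*(W)\otimes\Lambda$. The complexes $\CF(k)$ and $\CF(-k)$ are
dual under a pairing $\langle\cdot\,,\cdot\rangle$ of degree $-2n$. The quantity
$$
\tA(y)=A(y)+\kappa|y|
$$
does not depend on the capping of a generator $y$.

\subsection{Quantum cohomology of $W$}\label{sec:QH}

Take a compatible almost complex structure which is standard near $E$. A
holomorphic sphere not contained in $E$ intersects $E$ non-negatively, hence has
non-positive area and is constant. It follows that multiplication by
$\pi^*H^{>0}(X)$ is undeformed. Therefore
$$
I=\pi^*H^{>0}(X)\otimes\Lambda
$$
is a nilpotent ideal, and it contains the point class $\pt$. The coefficient of
the unit, $\chi_0(b)=\langle\pt,b\rangle$, is a ring homomorphism
$\QH\to\Lambda$.

For dimension reasons only the lines in $E$ contribute to the product, cf.\
\cite{Mc}. The powers $h_i^j$ with $j<n$ are classical, $h_ih_j=0$ for $i\ne j$,
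and
$$
h_i^n=-\pt-qh_i.
$$
Since $n\geq3$, the classes $f_i=-q^{-1}h_i^{N}$ are orthogonal idempotents
defined over $\Z$. Put $e=1-\sum f_i$. Then
\begin{equation}\label{eq:e}
e\QH=\Lambda e\oplus I,\qquad he=-mq^{-1}\pt,\qquad h^N(1-e)=-q(1-e).
\end{equation}

\subsection{Local Floer cohomology}

For a non-zero homogeneous class $y$ in the local Floer cohomology of an isolated
capped orbit $\bar x$, put
$$
s(y)=|y|+\hmu(\bar x).
$$
We use the following facts, with coefficients in a field.

\begin{itemize}
\item[(LF1)] We have $0\leq s\leq2n$. Suppose that $0<\delta\leq1$, that $x$ has
a Floquet multiplier other than one, and that
$\operatorname{dist}(\vartheta,\Z)\geq\delta/2$ for each multiplier
$e^{2\pi i\vartheta}\neq1$ on the unit circle. Then $s\leq2n-\delta$. Indeed, an
elliptic pair contributes at most $1-2\operatorname{dist}(\vartheta,\Z)$ to
$|\mu-\hmu|$ and a hyperbolic pair contributes zero; see \cite{SZ}. If all
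multipliers equal one, $\hmu$ is an integer.

\item[(LF2)] If no multiplier of $x$ other than one is a $k$-th root of unity, the
local Floer cohomology groups of $x$ and $x^k$ agree up to a shift of degree;
\cite{GG2}.

\item[(LF3)] A capped orbit with $\hmu=0$ and non-zero local cohomology in degree
zero is a \emph{symplectically degenerate maximum}. Suppose that a Hamiltonian
$G$ on $W$ has one, with action $\alpha$. Then, for every small $\eps>0$ and all
large $j$, the Floer cohomology of $G^{(j)}$ is non-zero in degree $-1$ for some
action interval contained in $(j\alpha,j\alpha+\eps)$; \cite[Theorem 1.17]{GG1}.
\end{itemize}

\subsection{Equivariant operations}\label{sec:equiv}

Since $W$ is monotone, the operations below are defined by the usual
transversality methods. See \cite{Se1,ShZ,Sh1} for the equivariant product,
\cite{Se2} for the connection, and \cite{SW} for the operators $\Sigma_a$ on
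quantum cohomology; cf.\ also \cite{Se3}. We recall the constructions, since we
need them with Floer complexes at all ends.

Let $Q\to B$ be a circle bundle with Euler class $u$ over a closed manifold.
Coupling the Floer equation on the fibers of $Q$ with Morse theory on $B$ gives a
parametrized Floer complex. Projective spaces $B$ yield the $S^1$-equivariant
complex. For an odd prime $p$, lens spaces yield the $\Z/p$-equivariant complex.
Its cohomology is a module over $H^*(B\Z/p;\F_p)=\F_p[u,\theta]$, where
$|\theta|=1$ and $\theta^2=0$.

For a cochain $\psi$ on $Q$, let $\iota_\psi$ count Floer cylinders with a marked
point, constrained by $\psi$ in the domain and by $h$ in the target. Up to signs,
$[d,\iota_\psi]=\iota_{\delta\psi}$, and $\iota_1=[q\partial_q,d]$ by the divisor
relation. Take for $\psi$ an angular cochain, whose coboundary is the pull-back of
$u$. Then $\iota_\psi$ corrects $uq\partial_q$ to a chain map $\nabla$ of degree
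two, the \emph{connection}. It is $u$-linear and satisfies
$\nabla(qv)=q\nabla v+uqv$. It is natural under pull-back of $Q$, commutes with
continuation maps up to homotopy, and equals $uq\partial_q+h$ on $\QH[u]$. Here
$h$ can be replaced by any integral class which agrees with $h$ on spheres.

Consider the cylinder $S$ with $p$ additional inputs placed along an orbit of
$\Z/p$. Feeding a class $a$ into each of them gives an operator $\Sigma_a$ between
the $\Z/p$-equivariant Floer cohomology groups of the two remaining ends. Modulo
$u$-torsion it has the following properties.

\begin{itemize}
\item[($\Sigma$1)] $\Sigma_a$ has degree $p|a|$, is Frobenius-linear in $a$, and
reduces modulo $(u,\theta)$ to multiplication by $a^p$.
\item[($\Sigma$2)] $\Sigma_a\Sigma_b=\pm\Sigma_{ab}$ and
$\langle\Sigma_av,w\rangle=\pm\langle v,\Sigma_aw\rangle$, with Koszul signs. We
take the pairing to be $u$-linear in the first argument.
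\item[($\Sigma$3)] $\nabla\Sigma_a=\Sigma_a\nabla$.
\end{itemize}

The first identity in ($\Sigma$2) is given by the $p$-fold cover of the
associativity homotopy, and the second by regarding an output as an input. For
($\Sigma$3), note that the projection $S\to S^1$ is equivariant, so $\psi$ extends
over the Borel construction of $S$. A marked point moving on $S$ gives a homotopy
from $\nabla\Sigma_a-\Sigma_a\nabla$ to the contribution of the $p$ additional
inputs. These are permuted freely, so their contribution is a transfer and is
annihilated by $u$.

The equivariant pair-of-pants power of $a$ is $P(a)=\Sigma_a(1)$. In the quantum
cohomology of $W$ we have
\begin{equation}\label{eq:classical}
P(\pt)=\pm u^{n(p-1)}\pt,\qquad
\langle1,\Sigma_bh\rangle=0\quad\text{for }b\in I.
\end{equation}
Indeed, for small perturbations, the curves being counted are close to constants
or to curves in $E$. Classes in $I$ are supported away from $E$, while $h$ is
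supported near $E$. So the first count is classical and the second is empty.

\section{Floer cohomology of a level}\label{sec:level}

\emph{From now on we assume that $\varphi$ has finitely many fixed points and
that its minimal periods are bounded.}

\subsection{Levels}

Choose an even integer $\nu$ divisible by all minimal periods, by the orders of
the roots of unity among the multipliers of the fixed points, and by the orders of
those one-periodic orbits which are torsion in $\pi_1(W)$. Let $\CK\subset\Z$ be
the set of integers coprime to $\nu$. For $k\in\CK$, the contractible orbits of
$H^{(k)}$ are the iterates $x^k$ of the contractible orbits of $H$, and (LF2)
applies to them.

The \emph{level} of $x$ is its augmented action $c(x)=A(\bar x)-\kappa\hmu(\bar
x)$. It is independent of the capping. A local class $y$ of $x^k$, with any
capping, satisfies
\begin{equation}\label{eq:level}
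\tA(y)=kc(x)+\kappa s(y).
\end{equation}
Likewise, $\tA-kc(x)$ is bounded, uniformly in $k$, on the generators of $\CF(k)$
near $x^k$.

The differential increases $\tA$ by at most $\kappa$. Hence, for a level $c$ and
$k\in\CK$ with $|k|$ large, the generators with $kc(x)\leq kc$ span a subcomplex.
So do those with $kc(x)<kc$, and we say that they lie \emph{below $c$}. Denote by
$C_k(c)$ the quotient of the first subcomplex by the second. The complexes
$C_k(c)$ and $C_{-k}(c)$ are dual.

\subsection{Floer data of small curvature}

To make an operation descend to the complexes $C_k(c)$, we need it to increase the
action by much less than $|k|$. The usual interpolation between Hamiltonians does
not achieve this when the ends rotate.

Consider a compact family of genus zero surfaces $S$ with parametrized cylindrical
ends. Assign to the ends vectors $\alpha_i\in\Z^r$, with equal sums over inputs and
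outputs, and arbitrary integers $l_i$. For $K\in\Z^r$, give the $i$-th end the
\emph{weight} $k_i=K\cdot\alpha_i+l_i$, that is, the Hamiltonian $H^{(k_i)}$.

\begin{Lemma}\label{lemma:data}
For every $\eps>0$ there are a constant $C$ and, for all $K$, Floer data on this
family whose solutions increase the action by at most $\eps|K|+C$. These data can
be chosen compatibly with gluing, and any two choices are joined by a homotopy of
such data.
\end{Lemma}

\begin{proof}
Choose a family of maps $w\colon S\to(\R/\Z)^r$, equal on the $i$-th end to
$\alpha_it+\tau_i$ for some constants $\tau_i$ depending on the parameter. This is
possible since $S$ has genus zero and the choices of $dw$ form a convex set.

Enlarge the parameter space by independent variables $\rho_i\in\R/\Z$. Over the
enlarged space choose functions $f\colon S\to\C$ equal to
$\exp2\pi\sqrt{-1}(l_it-\rho_i)$ on the $i$-th end. Germs $\R^2\to\R^2$ of infinite
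multiplicity have infinite codimension, \cite{To}. So for a generic family every $f$
has finitely many zeros.

Next choose functions $\beta\colon S\to[0,1]$ which vanish near the zeros of $f$,
equal one on the ends, and satisfy
$$
\max|H|\cdot\int_S|d\beta\wedge dw|<\eps.
$$
For one value of the parameter, cut-off functions in small discs around the zeros
will do. They also work for nearby values. The conditions are convex, so we can
patch by a partition of unity on the parameter space.

None of these choices depends on $K$. Now set $\rho_i=K\cdot\tau_i$ and
$$
\sigma=K\cdot w+\tfrac1{2\pi}\arg f\in\R/\Z.
$$
On the $i$-th end $\sigma=k_it$, so the Hamiltonian one-form $\beta
H_\sigma\,d\sigma$ has the required asymptotics. Its curvature is
$H_\sigma\,d\beta\wedge d\sigma$, since the Poisson bracket term vanishes. The
integral of the norm of the curvature is at most $\eps|K|+C$, and the energy
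identity gives the estimate. Small perturbations needed for transversality do not
affect it.

All three choices extend from closed subsets of the parameter space, which gives
the homotopies. Near a boundary stratum of broken surfaces, treat the phases $\rho$
of the necks as further independent variables. On a collar of the stratum,
interpolate in the same way from the glued data to data independent of these
variables. Induction over the strata gives compatibility with gluing.
\end{proof}

We apply the lemma with $|K|\to\infty$, in such a way that each weight either is
fixed or belongs to $\CK$ and is comparable to $|K|$. Only finitely many families
are used at a time, and $\eps$ is small compared with the gaps between levels.
Suppose that all inputs of large weight satisfy $k_ic(x_i)\leq k_ic$. By
\eqref{eq:level}, so does an output of large weight. If one of the inputs lies below
$c$, an output of large weight lies below $c$ and an output of fixed weight is zero.
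Therefore \emph{the operations and the homotopies between them descend, with $C_k(c)$
at each end of large weight and the full complex $\CF(k)$ at each end of fixed
weight.}

\subsection{The algebra of a level}

Continuation maps between neighboring $k\in\CK$ are now homotopy equivalences of
the complexes $C_k(c)$. We use them to identify the cohomology groups for large
positive $k$ with one $\Lambda$-module $V_+(c)$, and for large negative $k$ with
$V_-(c)$. Both are modules over $\QH$. The pair-of-pants product makes $V_+(c)$ a
graded commutative and associative $\QH$-algebra, possibly without unit.

Over a field, $V_-(c)$ is dual to $V_+(c)$. Depending on whether the output weight
is negative or zero, we also have products
$$
V_-(c)\otimes V_+(c)\to V_-(c)\quad\text{and}\quad V_-(c)\otimes V_+(c)\to\QH.
$$
They are the transposes of the multiplication in $V_+(c)$ and of the action of
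$\QH$.

\begin{Lemma}\label{lemma:low}
Let $l\in\CK$ with $|l|$ large. Suppose that $b\in\QH$, over any ground ring, is
represented in $\CF(l)$ by a cocycle lying below $c$. Then multiplication by $b$ is
null-homotopic on $C_k(c)$ for large $|k|$.
\end{Lemma}

\begin{proof}
By duality we may assume that $k$ has the sign of $l$. Take a pair of pants with
input weights $k$ and $l$ and output weight $k'\in\CK$, where $|k'-k-l|\leq\nu$. Use
$\sigma=kw_1+lw_2+\frac1{2\pi}\arg f$, with $w_1$ and $w_2$ constant near the support
of $d\beta$. The curvature is then bounded independently of $k$ and $l$. By
\eqref{eq:level}, the product with the given cocycle is the zero map $C_k(c)\to
C_{k'}(c)$.

Now fix $l$ and let $|k|\to\infty$. By Lemma \ref{lemma:data}, this map is homotopic
to multiplication by $b$ followed by continuation. The latter is a homotopy
equivalence.
\end{proof}

\subsection{Equivariant cohomology of a level}

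Fix a prime $p\nmid\nu$ and a level $c$, and work over $\F_p$. For the operations
$\Sigma_a$, their homotopies and the equivariant continuation maps, we pull the
Hamiltonian one-form back from the quotient surface by $\Z/p$. The two distinguished
ends then have weights divisible by $p$. The same one-form is used over the whole
Borel construction, and on the cylinder it is just $H^{(pk)}dt$. In particular, the
equivariant differential and $P$ preserve the action filtration.

The coefficient of $u^j$ in any of these operations lowers $\tA$ by at least $2\kappa
j$ minus a constant. So the operations are polynomial in $u$.

Let $L_\pm$ be the $\Z/p$-equivariant cohomology of $C_{pk}(c)$ modulo $\theta$, for
large $k\in\CK$ of the given sign, and let $L_0=\QH[u]$. For $v\neq0$ in one of these
modules, $\ord v$ is the largest $j$ such that $u^j$ divides $v$.

\begin{Lemma}\label{lemma:free}
\begin{itemize}
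\item[(i)] The equivariant cohomology of $C_{pk}(c)$ is free over
$\Lambda[u,\theta]$, and $L_\pm/uL_\pm=V_\pm(c)$.
\item[(ii)] The map $P$ sends a homogeneous basis of $V_\pm(c)$ to linearly
independent elements of $L_\pm$.
\item[(iii)] Let $\xi\in V_\pm(c)$ be homogeneous and non-zero. For every large
$k\in\CK$ of the given sign, there is a non-zero local class $y$ of $H^{(k)}$ at level
$c$ with
$$
|y|=|\xi|\quad\text{and}\quad p\,s(y)\geq2\ord P(\xi).
$$
\end{itemize}
\end{Lemma}

\begin{proof}
We follow \cite{Sh1}. The spectral sequence of the action filtration on $C_k(c)$
starts with the sum $G_k$ of the local cohomology groups of the capped orbits at level
$c$. By (LF2), its rank over $\Lambda$ is independent of $k$. Let $G^{\rm eq}_{pk}$ be
the corresponding sum of local equivariant groups.

The local equivariant product is an isomorphism on Tate cohomology, \cite[Section
10]{ShZ}. So the local version of $P$ identifies $G^{\rm eq}_{pk}[u^{-1}]$ with the
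Frobenius twist of $G_k$ tensored with $\F_p[u^{\pm1},\theta]$. Since $G_k$ and
$G_{pk}$ have equal rank, the local Smith inequality is an equality. Hence $G^{\rm
eq}_{pk}$ is free over $\Lambda[u,\theta]$, with reduction $G_{pk}$.

Let $b(k)$ be the action drop of the first non-zero differential in the spectral
sequence of $C_k(c)$, and $b(k)=\infty$ if there is none. For the Tate complex of
$C_k(c)^{\otimes p}$, the first non-zero differential has drop $p\,b(k)$; see
\cite{Sh1}. The equivariant product is filtered and is an isomorphism on the first
page, so the same holds for the Tate complex of $C_{pk}(c)$. It also holds before
inverting $u$, because $G^{\rm eq}_{pk}$ has no $u$-torsion. As $G^{\rm eq}_{pk}\to
G_{pk}$ is onto, we get
$$
b(pk)\geq p\,b(k).
$$

The ranks of $G_k$ and of $H^*(C_k(c))$ do not depend on $k$. So if $b(k)$ is finite
for one large $k$, it is finite for all $p^jk$. But a finite $b(k)$ is at most
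$\kappa(2n+1)$ by \eqref{eq:level} and (LF1). Thus $b(k)=\infty$, and all these spectral
sequences degenerate. This gives (i). It also gives (ii), by passing to leading terms.

For (iii), let $\bar\xi\in G_k$ be the leading term of $\xi$ and $\alpha$ its action.
Let $y$ be a non-zero component of $\bar\xi$. The leading term of $P(\xi)$ is the local
power of $\bar\xi$, which is non-zero and has action $p\alpha$. As the associated graded
module has no $u$-torsion, this leading term is divisible by $u^j$, where $j=\ord
P(\xi)$. Therefore $H^{(pk)}$ has a local class $y'$ at level $c$ with action $p\alpha$
and degree at most $p|\xi|-2j$. By \eqref{eq:level},
$$
0\leq s(y')=p\,s(y)+|y'|-p|\xi|\leq p\,s(y)-2j.\qedhere
$$
\end{proof}

By (i), properties ($\Sigma$1)--($\Sigma$3) hold exactly on $L_+$, $L_0$ and $L_-$, and
the pairing of $L_+$ with $L_-$ is perfect modulo $u$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

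We keep the assumptions of Section \ref{sec:level} and derive a contradiction. The levels
filter $\CF(k)$, and $e\QH\neq0$. So there are levels at which $eV_+$ is non-zero over
$\Q$. Let $c$ be the largest of them and $c'$ the smallest. Write $V_\pm=V_\pm(c)$, and
let $L_\pm$ refer to the level $c$.

We consider primes $p\nmid\nu N$ so large that $H^*(W;\Z)$ and the integral cohomology of
each level have no $p$-torsion. For such $p$, the levels with $eV_+\neq0$ over $\F_p$ are
the same as over $\Q$.

\begin{Proposition}\label{prop1}
For every large prime $p$, there is a non-zero class $\xi\in eV_-$ over $\F_p$ of degree
$2n$ such that
$$
\ord P(\xi)\geq n(p-1)/2.
$$
If $c=c'$, then $\ord P(\xi)\geq n(p-1)$.
\end{Proposition}

\begin{Proposition}\label{prop2}
Assume that $c'<c$. There is a constant $C$, independent of $p$, with the following
property. For every large prime $p$ and every non-zero $\xi\in eV_-$ over $\F_p$ of degree
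$2n$, the number $np-\ord P(\xi)$ is within $C$ of an integer multiple of $pN$.
\end{Proposition}

Take $\xi$ from Proposition \ref{prop1}. Then $np-\ord P(\xi)\leq n(p+1)/2$. Since
$N=n-1>n/2$, this is less than $pN-C$ for large $p$. Enlarging $C$ so that $C\geq n$, we
obtain in both cases
\begin{equation}\label{eq:order}
\ord P(\xi)\geq np-C.
\end{equation}

Consider the finitely many multipliers $e^{2\pi i\vartheta}\ne1$ of the fixed points which
lie on the unit circle. For a sufficiently small $\delta\in(0,1)$ there are arbitrarily
large $k\equiv1\pmod\nu$ with
\begin{equation}\label{eq:k}
\operatorname{dist}(k\vartheta,\Z)\geq\delta/2\quad\text{for all these $\vartheta$.}
\end{equation}
Indeed, for rational $\vartheta$ the distance is at least $1/\nu$. For irrational
$\vartheta$ the inequality fails on a subset of this progression of relative density
$\delta$.

Fix $p$ with $2C/p<\delta$, and then a large $k$ as in \eqref{eq:k}. By Lemma
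\ref{lemma:free}(iii) and \eqref{eq:order}, the Hamiltonian $H^{(-k)}$ has a local class
$y$ at level $c$ with $|y|=2n$ and $s(y)>2n-\delta$. By (LF1), all multipliers of its orbit
equal one and $s(y)=2n$. So the mean index of this capped orbit is zero. Reversing it, we
get a symplectically degenerate maximum of $H^{(k)}$ with action $kc$.

Apply (LF3) with $\eps<\kappa$ and a large $j\in\CK$. It gives a local class $y'$ of
$H^{(jk)}$ of degree $-1$ with action in $(jkc,jkc+\eps)$. Thus
$$
jkc-\kappa<\tA(y')<jkc.
$$
By \eqref{eq:level}, for large $j$ its level is $c$, and then $s(y')<0$. This contradicts
(LF1). It remains to prove the two propositions.

\section{Proof of Proposition \ref{prop1}}\label{sec:prop1}

\subsection{Characters}

We work over $\F_p$. The levels above $c$ have trivial $e$-part. So for large $k>0$ the
class $e$ is represented in $\CF(k)$ by a cocycle $z$ involving only levels at most $c$.
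Multiplying by $e$, we may assume that its class $t\in V_+$ lies in $eV_+$.

The power $z^j$ represents $e$ in a weight close to $jk$ and projects to $t^j$. If
$t^j=0$, then $e$ is represented below $c$, and Lemma \ref{lemma:low} gives $eV_+=0$. This
is false. So $t$ is not nilpotent.

Let $\bar\Lambda=\bar\F_p[q^{\pm1/N}]$. By a \emph{character} we mean a homomorphism of
graded $\Lambda$-algebras $\chi\colon V_+\to\bar\Lambda$ which is non-zero on $eV_+$. The
algebra $V_+/(q-1)$ is finite-dimensional and supercommutative, and the image of $t$ in it
is not nilpotent. So it has a homomorphism to $\bar\F_p$ which is non-zero on $t$. This
homomorphism vanishes on odd classes. Multiplying its value on $v$ by $q^{|v|/2N}$ gives a
character. Thus the set of characters is finite and non-empty.

A character determines a homomorphism $\QH\to\bar\Lambda$ which sends $e$ to one. By
\eqref{eq:e} this homomorphism is $\chi_0$, that is,
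$$
\chi(bv)=\chi_0(b)\chi(v)\quad\text{for $b\in\QH$, $v\in V_+$.}
$$

Extend the scalars to $\bar\Lambda$, and let $\xi_\chi\in V_-$ be the class dual to $\chi$.
It has degree $2n$ and lies in $eV_-$. Recall that the two products of $V_-$ with $V_+$ are
transposes. Hence, for $a\in V_+$,
\begin{equation}\label{eq:eigen}
a\,\xi_\chi=\chi(a)\,\xi_\chi\ \text{ in }V_-,\qquad
a\,\xi_\chi=\chi(a)\,\pt\ \text{ in }\QH.
\end{equation}

Put $\xi=\sum_\chi\xi_\chi$. This class is non-zero by the linear independence of
characters. It is invariant under the Galois group of $\bar\Lambda$ over $\Lambda$, so it is
defined over $\Lambda$. Since $P$ is additive, it suffices to estimate the order of
$\eta=P(\xi_\chi)\in L_-$ for each $\chi$.

\subsection{An operator of rank one}

Consider $\Sigma_{\xi_\chi}\colon L_+\to L_-$. For it, the input has weight about $pk$, the
$p$ copies of $\xi_\chi$ have weight about $-2k$, and the output has weight about $-pk$. By
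($\Sigma$2), \eqref{eq:eigen} and \eqref{eq:classical}, every $a\in V_+$ satisfies
\begin{align*}
\Sigma_{\xi_\chi}P(a)&=\chi(a)^p\,\eta,\\
\langle P(a),\eta\rangle&=\chi(a)^p\langle1,P(\pt)\rangle=\pm\chi(a)^p\,u^{n(p-1)},
\end{align*}
with a sign independent of $a$. Therefore
\begin{equation}\label{eq:rank1}
u^{n(p-1)}\,\Sigma_{\xi_\chi}v=\pm\langle v,\eta\rangle\,\eta
\end{equation}
for $v=P(a)$. By Lemma \ref{lemma:free}, these elements span a submodule of full rank in
$L_+$, and $L_-$ is torsion-free. So \eqref{eq:rank1} holds for all $v\in L_+$.

The pairing is perfect modulo $u$, so there is $v$ with $\ord\langle v,\eta\rangle=\ord\eta$.
For this $v$, \eqref{eq:rank1} gives
$$
2\ord\eta\geq n(p-1).
$$

\subsection{The case $c=c'$}

Now $c$ is the only level with a non-trivial $e$-part. So $eV_+$ is isomorphic to $e\QH$, with
$t$ corresponding to $e$. Thus $t^2=t$, $tV_+=t\QH$ and $\chi(t)=1$.

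Complete all modules $u$-adically, which does not change orders. By ($\Sigma$1) and
($\Sigma$2), the operator $\Sigma_t$ is a projector on $L_+$, and its image reduces modulo $u$
to $tV_+$. The submodule $\Sigma_tL_0\subset\Sigma_tL_+$ has the same reduction, and hence
$\Sigma_tL_0=\Sigma_tL_+$.

Given $v\in L_+$, write $\Sigma_tv=\Sigma_tb$ with $b\in L_0$. Using the two identities in
\eqref{eq:eigen} in turn, we get
$$
\langle v,\eta\rangle=\langle\Sigma_tv,\eta\rangle=\langle\Sigma_tb,\eta\rangle
=\langle b,P(\pt)\rangle.
$$
This is divisible by $u^{n(p-1)}$ for every $v$. So $\ord\eta\geq n(p-1)$. \qed

\section{Proof of Proposition \ref{prop2}}\label{sec:prop2}

Throughout this section $c'<c$. In the first two subsections we work over $\Z$, and no prime is
involved.

\subsection{The point class over the integers}

\begin{Lemma}\label{lemma:pt}
There is a torsion class $\tau\in H^2(W;\Z)$ such that multiplication by $\pt+q\tau$ is
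null-homotopic over $\Z$ on $C_k(c)$ for large $|k|$.
\end{Lemma}

\begin{proof}
Fix a large $l>0$ in $\CK$. Let $Y$ be the quotient of $\CF(-l)$ by the subcomplex lying below
$c'$. Its dual is the subcomplex of $\CF(l)$ spanned by the levels at most $c'$. Let
$\rho\colon\QH^0\to H^0(Y)$ be the natural map. We claim that, for $b\in\QH^0$ and $j\geq1$,
\begin{equation}\label{eq:pure}
\rho(b)\in jH^0(Y)\ \Longrightarrow\ j\mid\chi_0(b).
\end{equation}
Indeed, in this case the reduction of $b$ modulo $j$ is represented below $c'$. By Lemma
\ref{lemma:low} over $\Z/j$, the class $b$ maps $V_-(c')$ into $jV_-(c')$. Choose a degree in
which $eV_-(c')$ modulo torsion is a non-zero lattice. Then $b/j$ is an endomorphism of this
lattice. By \eqref{eq:e} its only eigenvalue is $\chi_0(b)/j$, which is therefore an integer.

The groups $\QH^0$ and $H^0(Y)$ are finitely generated. Multiplying $b$ by the exponent of the
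torsion of $H^0(Y)$ shows that \eqref{eq:pure} also holds with $H^0(Y)$ taken modulo torsion. By
the Smith normal form, $\chi_0$ factors through a homomorphism $H^0(Y)\to\Z$.

This homomorphism is given by pairing with a cocycle of degree $2n$ in the dual of $Y$. The class
of that cocycle in
$$
\QH^{2n}=H^{2n}(W;\Z)\oplus qH^2(W;\Z)
$$
pairs with $\QH^0$ as $\pt$ does. So it equals $\pt+q\tau$ with $\tau$ torsion. The cocycle lies
below $c$, since $c'<c$, and Lemma \ref{lemma:low} applies.
\end{proof}

Put $h'=h-m\tau$. This class agrees with $h$ on spheres, and modulo every large prime. We use it to
define $\nabla$. The class $\tau$ is pulled back from $X$, so \eqref{eq:e} gives
$$
h'e=-mq^{-1}(\pt+q\tau).
$$
Hence multiplication by $h'e$ is null-homotopic on $C_k(c)$ over $\Z$.

\subsection{The residue}

Consider the parametrized complex for $B=\C P^1$. Its differential is $d+u\Delta$, where $u^2=0$ and
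$\Delta$ is defined by the family of cylinders with one end rotating. By Lemma \ref{lemma:data}, this
complex and its connection descend to $C_k(c)$ for all large $|k|$. So do the continuation maps between
neighboring weights, together with their homotopy inverses and the homotopies making them commute with
$\nabla$.

Fix one large negative $k_0\in\CK$, and write the connection on $C_{k_0}(c)[u]/u^2$ as
$\nabla=\iota+u\Gamma$. Here $\iota$ is multiplication by $h'$, and
\begin{equation}\label{eq:relations}
d\Delta+\Delta d=0,\qquad d\Gamma-\Gamma d=\iota\Delta-\Delta\iota,\qquad
\Gamma(qx)=q\Gamma x+qx.
\end{equation}
Let $\hat e$ be a chain map representing multiplication by $e$. By the previous subsection, there are
$\Lambda$-linear maps $R_1$ and $R_2$ over $\Z$ with
$$
\iota\hat e=dR_1+R_1d,\qquad\hat e\iota=dR_2+R_2d.
$$
Define
$$
D=\hat e\,\Gamma\,\hat e-\hat e\,\Delta R_1-R_2\Delta\,\hat e.
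$$
This is a chain map of degree zero, because \eqref{eq:relations} gives
$$
dD-Dd=\hat e(\iota\Delta-\Delta\iota)\hat e+\hat e\Delta\iota\hat e-\hat e\iota\Delta\hat e=0.
$$
Composing with $e$, we get an endomorphism of $eV_-$, again denoted by $D$. It satisfies
\begin{equation}\label{eq:Dq}
D(qx)=q(D+1)x.
\end{equation}

Let $\Pi$ be the product of the characteristic polynomials of $D$ on the lattices
$(eV_-)^j/\text{torsion}$, for $0\leq j<2N$. It is a monic polynomial with integer coefficients.

\subsection{Horizontal sections}

Now let $p$ be large and work over $\F_p$. Pull the complex for $\C P^1$ back to $S^3/(\Z/p)$, in a large
negative weight $pk$. On this lens space we have two choices of Floer data: the pulled-back data and the
invariant data $H^{(pk)}dt$. The second choice is also of the kind built in Lemma \ref{lemma:data}, with
$f=\beta=1$, since the ends rotate by multiples of $1/p$ and all the phases $\rho_i$ vanish. So for large
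$|k|$ the two choices give equivalent complexes on the level $c$, compatibly with $\nabla$.

The circle bundle $S^3/(\Z/p)\to\C P^1$ has Euler class $pu=0$. Thus pull-back tensors the cohomology with
the exterior algebra on $\theta$. Combining this with continuation from $k_0$ to $pk$ and with Lemma
\ref{lemma:free}(i), we get an isomorphism
\begin{equation}\label{eq:compare}
H^*\big(C_{k_0}(c)[u]/u^2;\F_p\big)\cong L_-/u^2L_-
\end{equation}
commuting with $\nabla$. In particular, comparing ranks, $\Delta$ vanishes on $V_-$.

\begin{Lemma}\label{lemma:lead}
Let $\eta\in L_-$ and $\nabla\eta=0$. Then the reduction $\eta_0$ of $\eta$ modulo $u$ lies in $eV_-$, and
$D\eta_0=0$.
\end{Lemma}

\begin{proof}
We have $h\eta_0=0$. By \eqref{eq:e}, $h$ is invertible on $(1-e)V_-$, so $\eta_0\in eV_-$. Using
\eqref{eq:compare}, represent $\eta$ modulo $u^2$ by $\hat ex+uy$, where $x$ is a cocycle representing
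$\eta_0$. Then $dy=-\Delta\hat ex$. Since $\nabla\eta=0$, there are $z$ and $z'$ with
$$
\iota\hat ex=dz,\qquad\Gamma\hat ex+\iota y=\Delta z+dz'.
$$
By the first equation $z-R_1x$ is a cocycle, and hence $\Delta z-\Delta R_1x$ is exact. Also, $\hat e\iota y$
differs from $R_2dy=-R_2\Delta\hat ex$ by an exact term. Applying $\hat e$ to the second equation, we see that
$Dx$ is exact.
\end{proof}

\begin{Lemma}\label{lemma:horizontal}
For every $\xi\in eV_-$, we have $\nabla P(\xi)=0$.
\end{Lemma}

\begin{proof}
Let $a\in V_+$, and consider $a\xi\in e\QH$. By Lemma \ref{lemma:pt}, the class $\pt$ acts by zero on $V_+$ over
$\F_p$. So $\chi_0(a\xi)=\pm\langle\pt\cdot a,\xi\rangle=0$, and $a\xi\in I$. By ($\Sigma$3),
$\nabla P(\xi)=\Sigma_\xi(\nabla1)=\Sigma_\xi h$. Therefore
$$
\langle P(a),\nabla P(\xi)\rangle=\pm\langle1,\Sigma_{a\xi}h\rangle=0
$$
by \eqref{eq:classical}. The elements $P(a)$ span a submodule of full rank in $L_+$, and the lemma follows.
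\end{proof}

\subsection{Integrality of the eigenvalues}

Let $r$ be the rank of $eV_-$ over $\Lambda$, and put $\Lambda'=\F_p[q^{\pm p}]$. The kernel of $\nabla$ on $L_-$ is
a module over $\Lambda'[u]$. Its rank is at least $r$, by Lemmas \ref{lemma:horizontal} and \ref{lemma:free}(ii).
It is saturated with respect to $u$, so its reduction modulo $u$ embeds in $V_-$. By Lemma \ref{lemma:lead}, the
kernel of $D$ on $eV_-$ has rank at least $r$ over $\Lambda'$.

By \eqref{eq:Dq}, $D$ acts on $q^j\ker D$ as the scalar $j$. For $0\leq j<p$, these submodules are independent, and
their ranks add up to at least $pr$. This is the rank of $eV_-$ over $\Lambda'$. Hence $D$ is diagonalizable modulo
$p$, with all eigenvalues in $\F_p$.

Thus $\Pi$ splits into linear factors modulo every large prime. By the Chebotarev density theorem its roots are
rational. Since $\Pi$ is monic, they are integers. Let $C_0$ bound their absolute values.

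Finally, let $\xi\in eV_-$ be non-zero of degree $2n$, and put $j=\ord P(\xi)$. Then $u^{-j}P(\xi)$ is horizontal, and
its reduction $\eta_0$ modulo $u$ is non-zero of degree $2np-2j$. Write $\eta_0=q^i\eta_0'$ with
$0\leq|\eta_0'|<2N$. By Lemma \ref{lemma:lead} and \eqref{eq:Dq}, we have $D\eta_0'=-i\,\eta_0'$. So $-i$ is a root of
$\Pi$ modulo $p$, and $i$ is within $C_0$ of a multiple of $p$. Since
$$
np-j=Ni+|\eta_0'|/2,
$$
the number $np-j$ is within $C=N(C_0+1)$ of a multiple of $pN$. This proves Proposition \ref{prop2}, and with it
Theorem \ref{thm:main}. \qed

\end{document}
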